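\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\sll}{\mathfrak{sl}_2}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\oW}{\overline{W}}

\begin{document}
\title{Virtual free products and profinite completions}
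\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated residually finite group splits over a finite subgroup whenever its profinite completion has an open subgroup which is a non-trivial free profinite product. Consequently, the number of ends of a finitely generated residually finite group is determined by its finite quotients. Results of this kind were known only within special classes of groups (cf. \cite{JSZ}, \cite{WiZ}).
\end{abstract}

\maketitle

\section{Introduction}

Between 1968 and 1971, J.R.~Stallings determined the finitely generated groups with more than one end (cf. \cite{St}).

\begin{thm}[J.R.~Stallings]\label{thm:stall}
A finitely generated group has more than one end if, and only if, it splits as a free product with amalgamation or as an HNN-extension over a finite group.
\end{thm}

A finitely generated residually finite group $G$ with infinitely many ends is therefore virtually a free product, and its profinite completion $\hG$ is virtually a free profinite product. It has been an open problem whether this implication can be reversed, and in particular whether one-endedness is a profinite property (cf. \cite[\S2.3]{BPZ}). The difficulty is that $G$ might meet all conjugates of the free factors of $\hG$ trivially. For pro-$p$ completions the answer is negative, as G.~Baumslag's parafree groups show (cf. \cite{Ba}).

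Positive answers were known under additional hypotheses. O.~Cotton-Barratt showed that having more than one end passes to finitely generated profinitely dense subgroups (cf. \cite{CB}). H.~Wilton and P.A.~Zalesskii detected the prime decomposition among $3$-manifold groups (cf. \cite{WiZ}). Recently A.~Jaikin-Zapirain, H.~Souza and P.A.~Zalesskii detected free products among subgroup separable fundamental groups of graphs of virtually free groups with virtually cyclic edge groups (cf. \cite{JSZ}). We solve the problem in general.

\begin{thmA}
Let $G$ be a finitely generated residually finite group. If some open subgroup of $\hG$ is a non-trivial free profinite product, then $G$ splits over a finite subgroup.
\end{thmA}

Without torsion the statement takes the following form.

\begin{corB}
A finitely generated, torsion free, residually finite group $G$ is a non-trivial free product if, and only if, $\hG$ is a non-trivial free profinite product.
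\end{corB}

The plan of the proof is the one by which Th.~Weigel and P.A.~Zalesskii decomposed virtually free pro-$p$ products (cf. \cite{WZ}). For each normal subgroup $U$ of finite index one factors out the part of $U$ lying in the free factors. One then splits the quotient, obtains from an Euler characteristic count a bound independent of $U$, and lets $U$ shrink. Here the last step is carried out by the shortening argument of E.~Rips and Z.~Sela.

In \cite{WZ} the quotients are virtually free. In our situation this is not known in advance, and most of the paper is spent on splitting them (cf. Thm.~\ref{thm:main}). We single out a smooth variety of $\SL_2$-representations in characteristic $p$ whose number of $\F_q$-points is divisible by a high power of $q$. A Helly type argument converts this divisibility into a valuation, and hence into an action on a tree with abelian arc stabilizers. Smoothness and point counts of representation varieties were used to study profinite completions by Jaikin-Zapirain (cf. \cite{JZ}). The passage from valuations to trees is due to M.~Culler, J.~Morgan and P.~Shalen (cf. \cite{CS}, \cite{MS}).

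In the language of ends the result reads as follows.

\begin{thmC}
Finitely generated residually finite groups with isomorphic profinite completions have the same number of ends.
\end{thmC}

\section{Preliminaries}

\subsection{Free profinite products}\label{ss:free}
Every finite subgroup of a free profinite product $A\amalg B$ is conjugate into $A$ or $B$, and $A\cap A^g=1$ for $g\notin A$ (cf. \cite{HeR}). Let $F$ be free profinite of finite rank $r$, and let $H$ be an open normal subgroup of index $n$ in $A\amalg F$. By the Kurosh theorem for open subgroups (cf. \cite[Thm.~9.1.9]{RZ}),
\begin{equation}\label{eq:kurosh}
H=A_H\amalg F_H,\qquad \operatorname{rk}F_H=1+rn-|A\amalg F:HA|>(r-1)n,
\end{equation}
where $F_H$ is free and $A_H$ is generated by subgroups of conjugates of $A$.

\subsection{Groups acting on trees}
A {\it pair} $(L,\caP)$ consists of a finitely generated group $L$ and a union $\caP$ of finitely many conjugacy classes of infinite cyclic subgroups. Subgroups of finite index become pairs by intersection. In an action or a splitting of a pair, each member of $\caP$ is required to fix a point. An action is {\it non-trivial} if $L$ fixes no point.

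We speak of a {\it surface pair} if $L$ is the fundamental group of a compact hyperbolic surface, each member of $\caP$ lies in a boundary subgroup, and each boundary subgroup contains a member of $\caP$. A group is {\it CSA} if its maximal abelian subgroups are malnormal. Virtually soluble subgroups of a torsion free CSA group are abelian.

The first result is a special case of the relative form of the main theorem of \cite{Gu} and its corollary. The hypotheses on arc stabilizers made there follow from malnormality and finite generation of the maximal abelian subgroups.

\begin{thm}[V.~Guirardel]\label{thm:rips}
Let $L$ be a non-abelian torsion free CSA group whose abelian subgroups are finitely generated. If a pair $(L,\caP)$ acts non-trivially on an $\R$-tree with abelian arc stabilizers, then it splits over an abelian (possibly trivial) group.
\end{thm}

In both parts of the next theorem the tree is the tree of cylinders of an abelian JSJ tree (cf. \cite[Thm.~9.5]{GL}, \cite{GL2}).

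\begin{thm}[V.~Guirardel, G.~Levitt]\label{thm:jsj}
Let $(L,\caP)$ be a pair which does not split over the trivial group, with $L$ non-abelian, torsion free and CSA.
\begin{itemize}
\item[(a)] If $(L,\caP)$ splits over an abelian group and is not a surface pair, then it acts non-trivially on a tree with abelian edge stabilizers in which segments of length $3$ have trivial stabilizer. The action extends to the group of automorphisms of $L$ preserving $\caP$.
\item[(b)] Suppose that $\caP=\emptyset$ and that the abelian subgroups of $L$ are cyclic. Then $L$ acts minimally on a tree, possibly a point, in which every edge joins a vertex with cyclic stabilizer to a vertex with non-abelian stabilizer $H$. The stabilizers of the edges at the latter vertex are distinct maximal cyclic subgroups of $H$. With them $H$ forms either a surface pair or a pair which does not split over an abelian group.
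\end{itemize}
\end{thm}

We call an action on a tree {\it tame} if it is non-trivial, edge stabilizers are virtually abelian, and segments of length $3$ have finite stabilizer.

\begin{lem}\label{lem:ascent}
Let $(\Gamma,\caP)$ be a pair, and let $L$ be a normal subgroup of finite index which is non-abelian, torsion free and CSA. Suppose that the pair $L$ splits over an abelian group. Then either $(\Gamma,\caP)$ has a tame action, or $L$ is a surface pair and $b_1(\Gamma)\leq2$.
\end{lem}

\begin{proof}
Suppose first that the pair $L$ splits over the trivial group. Form $\Gamma^\ast$ by amalgamating $P\times\Z$ to $\Gamma$ along $P$, for one $P$ in each class of $\caP$. The preimage of $L$ under the retraction $\Gamma^\ast\to\Gamma$ splits over the trivial group. By Theorem~\ref{thm:stall}, $\Gamma^\ast$ acts non-trivially on a tree with finite edge stabilizers. Each $P\times\Z$ fixes a vertex, which is the only vertex fixed by $P$. Hence $\Gamma$ fixes no vertex, and its action is tame.

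By Theorem~\ref{thm:jsj}(a), it remains to consider a surface pair $L$. By Nielsen realization (cf. \cite{Ke}), $\Gamma$ acts properly and isometrically on the universal cover of the surface. The surface underlying the quotient orbifold has first Betti number $b_1(\Gamma)$. If this is at least $3$, it contains an essential, non-peripheral, two-sided simple closed curve. The action on the dual tree is tame.
\end{proof}

Fix a finite generating set $\Sigma$ of a group $G$. The {\it length} of an action of $G$ on a tree is the minimum of $\max_{s\in\Sigma}d(x,sx)$ over all vertices $x$. The following is the shortening argument of Rips and Sela \cite{RS}, in the form allowing torsion (cf. \cite[\S4]{WR}, \cite[\S\S4--5]{GH}, and \cite{JS} for $C=1$).

\begin{thm}\label{thm:short}
Let $G$ be a finitely generated one-ended group which is not virtually abelian, and let $C\geq1$. Let $G\to G_n$ be epimorphisms such that every $g\neq1$ survives in almost all $G_n$. Suppose that each $G_n$ acts non-trivially on a tree $T_n$ with edge stabilizers of order at most $C$. Then for some $n$ the length of the action of $G$ on $T_n$ can be decreased by precomposing with an automorphism of $G$.
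\end{thm}

To match this with the sources, note that the actions of the $G_n$ are uniformly acylindrical. The lengths tend to infinity, since otherwise a limit of the $T_n$ would split $G$ over a finite group. In the rescaled limit, tripods and unstable arcs have finite stabilizers. As $G$ is one-ended, this limit is a graph of actions by \cite{Gu}, which is the situation in which the shortening automorphisms are constructed.

\subsection{Cohomology of affine varieties}
Throughout we fix a prime $p\geq5$ and put $k=\overline{\F}_p$. The letter $q$ denotes a power of $p$. For a separated $k$-scheme $X$ of finite type we write $H^i_c(X)$ for \'etale cohomology with compact support and coefficients in $\F_p$.

\begin{prop}\label{prop:coh}
Let $d=\dim X$.
\begin{itemize}
\item[(a)] $H^i_c(X)=0$ for $i>d$. Hence $H^d_c(X')\to H^d_c(X)$ is onto for $X'\subseteq X$ dense and open, and $H^d_c(X)\to H^d_c(X'')$ is onto for $X''\subseteq X$ closed.
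\item[(b)] Let $X$ be integral, with a proper, generically finite morphism to an affine variety. For $i<d$ every class in $H^i_c(X)$ dies in a finite cover of $X$.
\item[(c)] Let $X$ be affine, Cohen--Macaulay, of pure dimension $d$, and defined over $\F_p$. If $q$ divides $|X(\F_q)|$ for all $q$, then $H^d_c(X)=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal I$ be an ideal defining the boundary of a compactification $\overline X$. By the Artin--Schreier sequence, $H^i_c(X)$ is the group of Frobenius fixed elements of $H^i(\overline X,\mathcal I)$. This gives (a). In (b) one may take $\mathcal I=\mathcal L^{-1}$, where $\mathcal L$ is the pull-back of $\caO(1)$ from a projective closure of the affine variety. Since $\mathcal L$ is semiample and big, $H^i(\overline X,\mathcal L^{-1})$ dies in a finite cover for $i<d$ (cf. \cite[Prop.~7.3]{Bh}).

In (c), a Noether normalization $X\to\A^d$ is finite and flat. Extend it to a finite morphism $\pi\colon\overline X\to\mathbb P^d$ with $X$ schematically dense, and put $\mathcal L=\pi^\ast\caO(1)$. A Frobenius fixed class comes from $H^i(\overline X,\mathcal L^{-n})$ for every $n$. By Serre duality, the duals of these spaces have direct limit $\Ext^{d-i}_{\A^d}(\pi_\ast\caO_X,\caO)$, which vanishes for $i\neq d$. Thus $H^i_c(X)=0$ for $i\neq d$.

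The zeta function of $X$ is therefore congruent modulo $p$ to
$$\det(1-t\,\mathrm{Fr}\mid H^d_c(X))^{\pm1}$$
(cf. \cite[Fonctions $L$, Thm.~2.2]{De}). By hypothesis its logarithm lies in $pt\Z_p[[t]]$, so it is congruent to $1$. As $\mathrm{Fr}$ is invertible, $H^d_c(X)=0$.
\end{proof}

\section{Valuations at infinity}

An irreducible variety $B$ is {\it persistent} if some class in $H^{\dim B}_c(B)$ remains non-zero under pull-back by every proper surjective morphism. A point is persistent.

\begin{lem}\label{lem:residue}
Let $X$ be an irreducible affine variety, and let $P\subset X$ be a persistent prime divisor. Then every non-empty open subset $X^-$ of $X\setminus P$ is persistent. In particular, $\Gm$ is persistent.
\end{lem}

\begin{proof}
Let $d=\dim X$, and let $\beta\in H^{d-1}_c(P)$ be a class as in the definition. Lift its coboundary $\partial\beta\in H^d_c(X\setminus P)$ to $\alpha\in H^d_c(X^-)$. Suppose that $\alpha$ dies in a proper cover of $X^-$. We may take this cover integral and generically finite, and extend it to a proper morphism $X'\to X$ with $X'$ integral. Then $\partial\beta$ dies, so the pull-back of $\beta$ extends to a class in $H^{d-1}_c(X')$. By Proposition~\ref{prop:coh}(b) this class dies in a finite cover. Hence $\beta$ dies in a proper cover of $P$, a contradiction.
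\end{proof}

The next proof is modelled on that of Helly's topological theorem. Proposition~\ref{prop:coh}(b) replaces the fact that, in characteristic $0$, boundary complexes of affine varieties have reduced rational homology only in the top degree (cf. \cite{Pa}).

\begin{prop}\label{prop:helly}
Let $X\to B$ be a dominant morphism of irreducible affine varieties. Suppose that $B$ is persistent and that $H^{\dim X}_c(X)=0$. Then $k(X)$ has a non-trivial real valuation $\nu$ which is trivial on $k(B)$ and satisfies $\nu(f)\leq0$ for all non-zero $f\in k[X]$.
\end{prop}

\begin{proof}
Let $x_0=1,x_1,\dots,x_n$ generate $k[X]$. The semivaluations $\nu\colon k[X]\to\R\cup\{\infty\}$ with $\nu\geq0$ on $k[B]$ and $\min_j\nu(x_j)=-1$ form a compact space. So it suffices, given non-zero $f_1,\dots,f_m\in k[X]$ and $N\geq1$, to find such a $\nu$ with $\nu(f_i)\leq1/N$ for all $i$.

The algebra $R_i=k[B][f_i^Nx_0,\dots,f_i^Nx_n]$ has fraction field $k(X)$. Choose a compactification $\overline X$ of $X$ mapping to projective closures of $B$ and of all $\Spec R_i$. Let $\Omega$ and $\Omega_i\subseteq\Omega$ be the preimages of $B$ and $\Spec R_i$. We claim that the $\Omega_i$ do not cover $\Omega$. Otherwise there is a Mayer--Vietoris spectral sequence
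$$E_1^{-s,t}=\bigoplus_{|I|=s+1}H^t_c(\Omega_I)\ \Longrightarrow\ H^{t-s}_c(\Omega),\qquad \Omega_I=\bigcap_{i\in I}\Omega_i.$$
Let $\Phi_s$ be the associated increasing filtration, and put $d=\dim X$, $b=\dim B$. As $X$ is dense in $\Omega_I$, the terms with $t\geq d$ vanish. Thus $H^b_c(\Omega)=\Phi_{d-b-1}$.

Now pass to the direct limit over the normalizations of $\overline X$ in all finite extensions of $k(X)$. Each $\Omega_I$ is proper and generically finite over $\prod_{i\in I}\Spec R_i$. So in the limit the terms with $t<d$ vanish, and $\Phi_{d-b-1}=0$ in degree $b$. Hence every class of $H^b_c(\Omega)$ dies in a finite cover. Since $\Omega\to B$ is proper and surjective, this contradicts persistence.

Choose a point of $\Omega$ outside all $\Omega_i$, and a discrete valuation $\nu$ centred there. It is non-negative on $k[B]$, but not on any $R_i$. In particular $\min_j\nu(x_j)<0$. Scaling this minimum to $-1$, we obtain $N\nu(f_i)<1$ for all $i$.
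\end{proof}

\section{Neutral representations}

In this section $W$ is a finitely generated group. A {\it module} is a finite dimensional representation over $k$; its image is finite. Put
$$h(V)=h_W(V)=\dim H^1(W,V)-\dim H^0(W,V)=\dim Z^1(W,V)-\dim V.$$
This function is subadditive on short exact sequences and upper semicontinuous in families.

\subsection{Neutral modules}
A module $M$ is {\it neutral} if $h(M\otimes V)\geq\dim M\cdot h(V)$ for all modules $V$. This is a closed condition, preserved by direct sums and tensor products.

\begin{lem}\label{lem:max}
Let $M$ be neutral, and let $Q$ be the image of $W$ in $\GL(M)$. Then $h(N\otimes V)=\dim N\cdot h(V)$ for every $Q$-module $N$ and every module $V$.
\end{lem}

\begin{proof}
Fix $V$. Put $f(N)=h(N\otimes V)/\dim N$, and let $\mu$ be the maximum of $f$ on simple $Q$-modules. By subadditivity $f\leq\mu$, and the class of $Q$-modules with $f=\mu$ is closed under non-zero subquotients. It is also closed under direct sums and under tensoring with $M$.

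For large $n$ the regular module $kQ$ is a quotient of $(k\oplus M)^{\otimes n}$: restrict polynomials to a regular orbit in $M^\ast$ (cf. \cite{BK}). So the class contains a non-zero free $kQ$-module, and hence all non-zero $Q$-modules.
\end{proof}

By Shapiro's lemma, neutral modules stay neutral on subgroups of finite index.

Call $\alpha\in Z^1(W,N)$ {\it liftable} if it lifts along every surjection of modules $N'\to N$. By finite dimensionality, the liftable cocycles form the image of $Z^1(W,kQ\otimes N)$ for every sufficiently large finite quotient $Q$ of $W$. In particular a liftable cocycle has liftable lifts. Let $\lambda=\lambda_W$ be the dimension of the space of liftable cocycles with values in $k$. If $I_Q$ is the augmentation ideal, then
\begin{equation}\label{eq:lambda}
\lambda_W=h(kQ)-h(I_Q)+1\qquad\text{for large }Q.
\end{equation}

\begin{lem}\label{lem:lift}
Let $N$ be neutral. The liftable cocycles in $Z^1(W,N)$ form a space of dimension $\lambda\dim N$. A cocycle $\alpha$ is liftable if, and only if, the extension $0\to N\to E_\alpha\to k\to0$ which it defines is neutral.
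\end{lem}

\begin{proof}
The dimension in question is $h(kQ\otimes N)-h(I_Q\otimes N)+\dim N$, so Lemma~\ref{lem:max} gives the first claim. Let $\beta\in H^1(W,V)$. Up to sign, $\alpha\cup\beta$ is the obstruction to lifting $\beta$ to $E_\alpha\otimes V$, and also the obstruction to lifting $\alpha$ to $N\otimes E_\beta$. Moreover, every obstruction to lifting $\alpha$ is the image of such a product. So both conditions say that $\alpha\cup\beta=0$ for all $V$ and $\beta$.
\end{proof}

\subsection{The variety of neutral representations}

\begin{prop}\label{prop:smooth}
Let $H$ be $\Gm$ or $\SL_2$. The neutral representations $W\to H(k)$ form a smooth closed subvariety of $\Hom(W,H)$ of pure dimension $\lambda\dim H$, defined over $\F_p$. Its tangent spaces consist of the liftable cocycles with values in the Lie algebra of $H$.
\end{prop}

\begin{proof}
Let $n$ be the degree of $H$. For a module $V$, the space $Z^1(W,\rho\otimes V)$ is the kernel of a Fox matrix over the coordinate ring of $\Hom(W,H)$. Let $Z$ be the subscheme defined, for all $V$, by the minors expressing that this kernel has dimension at least $n\dim Z^1(W,V)$. Its $k$-points are the neutral representations, and they form a Galois invariant set.

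At these points the inequalities are equalities by Lemma~\ref{lem:max}. Hence, over a finite local $k$-algebra $\Lambda$, a deformation of such a point lies in $Z(\Lambda)$ exactly when all the kernels have dimension $n\dim\Lambda\cdot\dim Z^1(W,V)$. This means that $\Lambda^n$ is a neutral module.

Let $\rho\in Z(\Lambda)$ have image $Q$, and let $\Lambda'\to\Lambda$ be a small extension. The preimage of $Q$ in $H(\Lambda')$ is an extension of $Q$ by a $Q$-module $N$. Embed $N$ in a free $kQ$-module $N'$. As $H^2(Q,N')=0$, this extension is isomorphic to
$$\{\,(x,g)\in N'\rtimes Q\mid x+N=\beta(g)\,\}$$
for some $\beta\in Z^1(Q,N'/N)$. Since $E_\beta$ is a $Q$-module, $\beta$ is liftable on $W$. Let $\alpha\in Z^1(W,N')$ be a liftable lift. Then $(\alpha,\rho)$ is a lift of $\rho$ whose image acts faithfully on the neutral module $E_\alpha\oplus kQ$. By Lemma~\ref{lem:max} it lies in $Z(\Lambda')$. Thus $Z$ is smooth. The remaining claims follow from Lemma~\ref{lem:lift}.
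\end{proof}

For $H=\SL_2$ we denote this variety by $Z(W)$, and put $X(W)=Z(W)/\!/\SL_2$. The points of $X(W)$ are the characters of neutral representations, and $k[X(W)]$ is integral over the algebra generated by traces. Put $S=\SL_2(\F_q)$. Congruences between rational numbers are understood in $\Z_{(p)}$.

\begin{lem}\label{lem:quot}
Suppose that $\lambda\geq2$.
\begin{itemize}
\item[(a)] The fibres of $Z(W)\to X(W)$ have dimension at least $3$, with equality over irreducible characters. The number $m(y)$ of $\F_q$-points over $y\in X(W)(\F_q)$ satisfies $m(y)/|S|\equiv1\pmod q$.
\item[(b)] $X(W)$ is Cohen--Macaulay of pure dimension $3(\lambda-1)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Over an irreducible character the fibre is a $\PGL_2$-torsor, so $m(y)=|S|$. Let $y=\chi+\chi^{-1}$. If $\chi$ is not defined over $\F_q$, all $\F_q$-points of the fibre are semisimple, and $m(y)=q^2-q$. Otherwise one chooses an invariant line and a liftable cocycle in $Z^1(W,\chi^2)$. This gives $m(y)=(q+1)(2q^\lambda-q)$ if $\chi^2\neq1$, and $m(y)=1+(q+1)(q^\lambda-1)$ if $\chi^2=1$. The claims follow.

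(b) The reducible locus has dimension at most $2\lambda+1<3\lambda$, which gives the dimension. We apply Luna's theorems in characteristic $p$ (cf. \cite{BR}). Near an irreducible character $X(W)$ is smooth. Near $\chi+\chi^{-1}$ with $\chi^2\neq1$ it is \'etale locally the quotient of a smooth variety by a torus, and so Cohen--Macaulay (cf. \cite{HoR}).

Let $\chi^2=1$. Choose $\lambda$ elements of $W$ on which no non-zero liftable homomorphism $W\to k$ vanishes identically. Taking the trace free parts of their images gives an equivariant morphism $Z(W)\to\sll^\lambda$, \'etale at the fixed point $\chi\oplus\chi$. So $X(W)$ is there \'etale locally $\sll^\lambda/\!/\SL_2$, which is Cohen--Macaulay (cf. \cite{Ha}).
\end{proof}

\subsection{The generic representation}
The neutral homomorphisms $W\to\Gm$ form an algebraic group. Let $T$ be its identity component, and let $L_W\subseteq\Hom(W,\Z)$ be the lattice of cocharacters of the torus $T$. Thus $\varphi\in L_W$ if, and only if, $t^\varphi$ is neutral for all $t\in k^\times$. Let $\theta_W\colon W\to\Hom(L_W,\Z)$ be the evaluation map. If $W'$ has finite index in $W$, the restriction of $\theta_W$ to $W'$ factors through $\theta_{W'}$.

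Let $Z_0$ be the irreducible component of $Z(W)$ through the trivial representation. It contains $T$, embedded diagonally. Let $\oW$ be the image of the tautological representation $\rho\colon W\to\SL_2(k[Z_0])$. Its kernel $K_W$ is characteristic in $W$ and contained in $\ker\theta_W$.

\begin{lem}\label{lem:generic}
Suppose that $\lambda\geq2$.
\begin{itemize}
\item[(a)] No non-trivial element of $\oW$ has trace $2$. The group $\oW$ is torsion free and CSA, and its abelian subgroups are finitely generated.
\item[(b)] If $x,y\in W$ commute in $\oW$, then $\theta_W(x)$ and $\theta_W(y)$ are linearly dependent.
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose that $\rho(g)\neq1$ has trace $2$. The initial term of $\rho(g)-1$ at the trivial representation is a non-zero equivariant polynomial map $\sll^\lambda\to M_2$ with square zero. This is impossible, because such maps lie in Amitsur's generic division algebra (cf. \cite[Ch.~14]{Sa}).

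An element of finite order has constant trace, hence trace $2$. So $\oW$ is torsion free, and its non-trivial elements are regular semisimple. In the normalizer of a maximal torus of $\SL_2$, the elements outside the torus have order $4$. Hence $\oW$ is CSA. Finally, an eigenvalue embeds an abelian subgroup in $R^\times/k^\times$ for a domain $R$ finite over $k[Z_0]$, and this group is finitely generated.

(b) The diagonal torus acts by conjugation on the restriction to $T$ of the tangent bundle of $Z_0$. One weight space is a vector bundle $\mathcal E$ whose fibre at $\chi$ consists of the liftable cocycles in $Z^1(W,\chi^2)$. Since $\rho(x)$ and $\rho(y)$ commute, each local section $\zeta$ of $\mathcal E$ satisfies
$$(\chi^2(y)-1)\,\zeta(x)=(\chi^2(x)-1)\,\zeta(y).$$
Suppose that $\theta_W(x)$ and $\theta_W(y)$ are independent. Then $\chi^2(x)-1$ and $\chi^2(y)-1$ are coprime in $\caO_{T,1}$. So $\zeta\mapsto\zeta(x)/(\chi^2(x)-1)$ is a linear map $\mathcal E_1\to\caO_{T,1}$. It sends the coboundary $g\mapsto\chi^2(g)-1$ to $1$, although this section vanishes at $\chi=1$. This is absurd.
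\end{proof}

\subsection{Cyclic splittings}

\begin{prop}\label{prop:glue}
Let $W=W_1\ast\cdots\ast W_\kappa\ast F_\sigma$, with $F_\sigma$ free of rank $\sigma$. Let each $W_j$ be the fundamental group of a finite graph of groups with infinite cyclic edge groups, and let $W_v$ run through all vertex groups. Suppose that some $\varphi\in L_W$ is non-zero on every edge group. Then a module is neutral if, and only if, it is neutral for every $W_v$. Moreover,
\begin{equation}\label{eq:lambdasum}
\lambda_W=\kappa+\sigma+\sum_v(\lambda_{W_v}-1).
\end{equation}
\end{prop}

\begin{proof}
Write $h_v=h_{W_v}$. As $h_\Z=0$, the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:mv}
h_W(V)\geq(\kappa+\sigma-1)\dim V+\sum_vh_v(V),
\end{equation}
with equality if no edge group fixes a non-zero vector. For $g\in\GL_m(k)$ let $M_g$ be the module $x\mapsto g^{\varphi(x)}$. It is neutral for diagonalizable $g$, hence for all $g$. Apply \eqref{eq:mv} to $M_g\otimes V$. The left side is constant in $g$, equality holds for generic $g$, and each term on the right is upper semicontinuous. Hence \eqref{eq:mv} is always an equality, and
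\begin{equation}\label{eq:const}
h_v(M_g\otimes V)=m\,h_v(V).
\end{equation}
This proves the `if' part. By semicontinuity, \eqref{eq:const} also holds for direct summands of the restriction of $V$ to $W_v$.

Let $A_m=k[\Z/m]$, regarded as a module of the form $M_g$, and let $V$ be any $W_v$-module. If $m$ is sufficiently divisible, $A_m\otimes V$ and $A_m^{\dim V}$ are isomorphic over each edge group at $v$. By gluing, $A_m\otimes V$ extends to $W$. It follows that $W$ induces the full profinite topology on $W_v$, so \eqref{eq:lambda} and \eqref{eq:mv} yield \eqref{eq:lambdasum}. Inducing inside a finite quotient, one also sees that $V$ is a direct summand of the restriction of a $W$-module. Thus \eqref{eq:const} holds for all $W_v$-modules.

Now let $M$ be neutral for $W$, and put $D_v(V)=h_v(M\otimes V)-\dim M\cdot h_v(V)$. Then $\sum_vD_v$ vanishes on $W$-modules. In a $W$-module, a direct summand over $W_v$ may be replaced by any $W_v$-module with the same restrictions to the edge groups at $v$, without changing the isomorphism types at the other vertices. So $D_v(V)$ depends only on these restrictions. Therefore
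$$m\,D_v(V)=D_v(A_m\otimes V)=\dim V\cdot D_v(A_m)=m\dim V\cdot D_v(k).$$
Finally, $D_v(kQ)=0$ for the image $Q$ of $W$ in $\GL(M)$. Hence $D_v=0$.
\end{proof}

\section{Virtually free profinite products}

\subsection{Groups meeting the factor virtually trivially}

\begin{thm}\label{thm:main}
Let $G$ be finitely generated and residually finite with $\hG=A\amalg F$, where $F$ is free profinite of rank $r\geq2$. Let $U$ be a normal subgroup of finite index in $G$ which meets every conjugate of $A$ trivially. Then $U$ contains a subgroup $W$, normal of finite index in $G$, which is the free product of $\kappa$ one-ended groups and a free group of rank $\sigma$, where $\kappa+\sigma>|G:W|$.
\end{thm}

\begin{proof}
We let $W\leq U$ run through a cofinal descending sequence of normal subgroups of finite index in $G$. `For small $W$' means for almost all terms. Write $\widehat W=A_W\amalg F_W$ as in \eqref{eq:kurosh}, and put $r_W=\operatorname{rk}F_W>|G:W|$. Since $Z^1(W,V)=Z^1(A_W,V)\oplus V^{r_W}$, neutrality of a module depends only on its restriction to $A_W$. Consequently
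\begin{equation}\label{eq:div}
|S|^{r_W}\ \text{ divides }\ |Z(W)(\F_q)|\qquad\text{for all }q.
\end{equation}
In particular $\lambda_W\geq r_W\geq2$. We show that $\kappa+\sigma\geq r_W$ for the Grushko decomposition of a small $W$.

\smallskip\noindent
{\bf Step 1:} {\it Let $1\neq g\in U$. For small $W$, the map $\theta_W$ is injective on the infinite cyclic group $\langle g\rangle\cap W$.}

By compactness there is a finite quotient $A_0$ of $A$ such that the image of $g$ in $A_0\amalg F$ is not conjugate into $A_0$. This image has infinite order, and $A_0\amalg F$ is virtually free. So for small $W$ there are a prime $\ell$ and a continuous homomorphism $\psi\colon\widehat W\to\Z_\ell$ which kills $A_W$, but not a generator $y$ of $\langle g\rangle\cap W$. All modules factoring through $\psi$ are neutral.

If $\ell\neq p$, the function $\chi\mapsto\chi(y)$ takes infinitely many values on neutral characters. If $\ell=p$, it is non-constant on the formal arc $(1+t)^\psi$ in $T$. In both cases it is non-trivial on $T$, so $\theta_W(y)\neq0$.

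\smallskip\noindent
{\bf Step 2:} {\it Let $J\leq U$. If $J$ has virtually abelian image in $U/K_W$ for infinitely many $W$, then $J$ is cyclic. The group $U$ is CSA. If $J$ is not cyclic, the rank of $\theta_W(J\cap W)$ tends to infinity.}

These ranks do not decrease as $W$ shrinks. Suppose that they attain a maximum at $W$. For $W'\leq W$ the induced map $\theta_{W'}(J\cap W')\to\theta_W(J\cap W)$ is then injective. By Step~1, $\theta_W$ is injective on $J\cap W$. Under the hypothesis of the first assertion the maximum is at most $1$, by Lemma~\ref{lem:generic}. So $J$ is torsion free and virtually cyclic, hence cyclic.

For $1\neq b\in U$, let $J$ be generated by all $g\in U$ with $[b^g,b]=1$. For small $W$, it normalizes the maximal abelian subgroup of $\oW$ containing the image of $\langle b\rangle\cap W$. So $J\cap W$ has abelian image in $\oW$, and $J$ is cyclic. Thus $U$ is CSA with cyclic abelian subgroups. The last assertion follows as well.

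\smallskip\noindent
{\bf Step 3:} Apply Theorem~\ref{thm:jsj}(b) to the one-ended factors in a Grushko decomposition of $U$. Let $H$ be a non-abelian vertex group, considered as a pair. Call $H$ {\it rigid} if no $H\cap W$ is a surface pair. By Lemma~\ref{lem:ascent}, no pair $H\cap W$ then splits over an abelian group.

{\it If $H$ is rigid and $W$ is small, the image of the pair $H\cap W$ in $\oW$ has no non-trivial action on an $\R$-tree with abelian arc stabilizers.}

Suppose that there is such an action for infinitely many $W$. Fix $W_0$ such that $\theta_{W_0}(H_0)$ has rank at least $3$, where $H_0=H\cap W_0$. For $W\leq W_0$ the image $\Gamma_W$ of $H_0$ in $U/K_W$ satisfies $b_1(\Gamma_W)\geq3$. By Theorem~\ref{thm:rips} and Lemma~\ref{lem:ascent}, infinitely many of the pairs $\Gamma_W$ have a tame action on a tree $T_W$. Rescale these trees by the lengths of the actions of $H_0$, and take an ultralimit. This is a non-trivial action of the pair $H_0$ on an $\R$-tree.

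Let $x,y\in H_0$ fix an arc. If the lengths are bounded along the ultrafilter, $x$ and $y$ fix a common edge in infinitely many $T_W$, and they commute by Step~2. Otherwise they act as translations along a long segment of $T_W$, so $[x,y]$ fixes a segment of length $3$. Then $[x,y]$ has finite order in infinitely many $\Gamma_W$, and is trivial by Step~1. By Theorem~\ref{thm:rips}, the pair $H_0$ splits over an abelian group, a contradiction.

\smallskip\noindent
{\bf Step 4:} Fix a small $W$, with Grushko decomposition $W=W_1\ast\cdots\ast W_\kappa\ast F_\sigma$. Each $W_j$ inherits a finite bipartite graph of groups from Step~3. Let $\caC$ be the set of all vertices with cyclic group, and let $z_c$ generate the group at $c\in\caC$. The letter $v$ will denote the other vertices, which are rigid or of surface type. Let $k_c$ and $m_v$ be the valencies, and put $\lambda_v=\lambda_{W_v}$. As $W$ is small and normal, the following hold.
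\begin{itemize}
\item[(i)] Some $\varphi\in L_W$ is non-zero on all $z_c$, by Step~1. So Proposition~\ref{prop:glue} applies.
\item[(ii)] All edge groups at $c$ equal $\langle z_c\rangle$, since by Step~1 the group $U$ induces the full profinite topology on its cyclic subgroups. By minimality, $k_c\geq2$.
\item[(iii)] $\theta_W(W_v)$ has rank at least $2$, by Step~2. Hence $\lambda_v\geq2$.
\item[(iv)] $m_v=0$ or $m_v\geq3$. Indeed, an edge group $C$ of a vertex group $H$ contributes $|H:(H\cap W)C|$ edges. This index tends to infinity, because the profinite closure of $C$ is abelian and $H$ is not virtually abelian.
\item[(v)] A vertex group of surface type is free of rank $\lambda_v$, and its $m_v\geq1$ edges correspond to the boundary components. Indeed, for a closed surface with orientation character $\omega$ one has $h(\chi\omega)<h(\omega)$ for all characters $\chi\neq1$, which is incompatible with (iii).
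\end{itemize}
From now on we assume that $\kappa+\sigma<r_W$.

\smallskip\noindent
{\bf Step 5:} Let
$$Y\subseteq(\A^1\setminus\{\pm2\})^{\caC}\times\prod_{v\text{ rigid}}X(W_v)$$
be the closed subscheme with one equation for each edge joining a rigid vertex $v$ to some $c$. The equation says that the coordinate $\tau_c$ is the trace of the corresponding copy of $z_c$ in $W_v$. Put
$$u_c=\frac{\tau_c-2}{\tau_c+2},\qquad\delta=\prod_cu_c^{k_c-1}.$$
For a scheme $B$ over the torus $\Gm^{\caC}$ with coordinates $u_c$, let $B^\delta\subset B\times\A^2$ be defined by $s^2-\delta t^2=1$. It is smooth over $B$ with geometric fibres $\Gm$.

{\it We claim that $q$ divides $|Y^\delta(\F_q)|$ for all $q$.}

Let $\gamma=(\gamma_c)$ run through the families of conjugacy classes of $S$. Let $n_v(\gamma)$ be the number of neutral representations $W_v\to S$ sending the edge generators to the prescribed classes. By Proposition~\ref{prop:glue},
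\begin{equation}\label{eq:count}
\frac{|Z(W)(\F_q)|}{|S|^{\kappa+\sigma}}=\sum_\gamma\ \prod_c|C_S(\gamma_c)|^{k_c-1}\prod_v\frac{n_v(\gamma)}{|S|}.
\end{equation}
By \eqref{eq:div}, the left side is congruent to $0$ modulo $q$.

Call a class {\it singular} if its trace is $\pm2$. A singular class has centralizer of order divisible by $q$. Any other class has size divisible by $q$, and centralizer of order $q-\varepsilon$, where $\varepsilon$ is the quadratic character of $\tr^2-4$. So $n_v(\gamma)/|S|$ is $p$-integral if $v$ has a neighbour with non-singular class. By Lemma~\ref{lem:quot}(a) this also holds if $m_v=0$. In all cases $q\,n_v(\gamma)/|S|$ is $p$-integral.

Suppose that $e>0$ edges end at vertices with singular class. By (ii), these vertices contribute at least $e/2$ factors $q$. By (iv), at most $e/3$ vertices $v$ contribute a denominator. So the term is congruent to $0$ modulo $q$.

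Now let no class be singular. Then $\gamma$ is determined by the traces $\tau_c$. Up to a sign independent of $\gamma$, the first product in \eqref{eq:count} is congruent to the quadratic character $(\frac\delta q)$. For rigid $v$, Lemma~\ref{lem:quot}(a) shows that $n_v(\gamma)/|S|$ is congruent to the number of points of $X(W_v)(\F_q)$ with the prescribed traces.

For $v$ of surface type all representations are neutral, as $W_v$ is free. The formula of Frobenius and Schur (cf. \cite[\S3]{LS}) gives
\begin{equation}\label{eq:frob}
\frac{n_v(\gamma)}{|S|}=\sum_{\xi}\iota(\xi)^a\Big(\frac{|S|}{\xi(1)}\Big)^{\lambda_v-1}\prod_{i=1}^{m_v}\frac{\xi(\gamma_i)}{|C_S(\gamma_i)|}.
\end{equation}
Here $\xi$ runs through the irreducible complex characters of $S$, $\iota$ is the Frobenius--Schur indicator, $a\geq0$ is the number of cross-caps, and the $\gamma_i$ are the boundary classes. Only the Steinberg character has degree divisible by $p$. It has degree $q$, indicator $1$, and value $\varepsilon$ on non-singular classes. So \eqref{eq:frob} is congruent to $(-1)^{\lambda_v-1+m_v}$.

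Altogether, $\sum_{y\in Y(\F_q)}(\frac{\delta(y)}q)\equiv0\pmod q$. The fibre of $Y^\delta$ over $y$ has $q-(\frac{\delta(y)}q)$ points, and the claim follows.

\smallskip\noindent
{\bf Step 6:} Let $Z^\circ\subseteq Z(W)$ be the open set where no $z_c$ has trace $\pm2$, and let $\pi\colon Z^\circ\to Y$ be the natural map. By (i), $Z^\circ$ meets $Z_0$. Let $Y_0$ be the closure of $\pi(Z^\circ\cap Z_0)$.

{\it We claim that $H^{\dim Y_0^\delta}_c(Y_0^\delta)=0$.}

For $v$ of surface type, the representations with prescribed non-singular boundary traces form a non-empty variety, since \eqref{eq:frob} is non-zero. Being cut out by $m_v$ equations, it has dimension at least $3\lambda_v-m_v$. Equality holds by \eqref{eq:frob}, as $S$ has $q+3$ non-trivial irreducible characters, all of degree at least $(q-1)/2$ and bounded by $2$ on non-singular classes.

The gluing which underlies \eqref{eq:count} and Lemma~\ref{lem:quot}(a) now show that $\pi$ is onto, and that its fibres have dimension at least
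$$f=3(\kappa+\sigma)+\sum_c(k_c-1)+\sum_{v\text{ not rigid}}(3(\lambda_v-1)-m_v).$$
Equality holds where the characters at all rigid vertices are irreducible. From \eqref{eq:lambdasum} and $\sum k_c=\sum m_v$ we get
$$\dim Y\leq3\lambda_W-f=|\caC|+\sum_{v\text{ rigid}}(3(\lambda_v-1)-m_v).$$
So by Lemma~\ref{lem:quot}(b), $Y$ is a complete intersection in a Cohen--Macaulay variety. Thus $Y$ is Cohen--Macaulay of pure dimension $3\lambda_W-f$. By Step~5 and Proposition~\ref{prop:coh}(c), $H^{\dim Y^\delta}_c(Y^\delta)=0$.

By (iii) and Lemma~\ref{lem:generic}, the image of $W_v$ in $\oW$ is non-abelian and has no non-trivial unipotent element. Hence it is absolutely irreducible. Therefore $\dim Y_0=3\lambda_W-f=\dim Y$, and Proposition~\ref{prop:coh}(a) gives the claim.

\smallskip\noindent
{\bf Step 7:} Let $B_0$ be the closure of the image of $Y_0$ in $\Gm^{\caC}$. Along the characters $t^\varphi$ with $t\to\infty$, all $\tau_c$ tend to infinity. So $B_0$ contains the identity element. For an irreducible closed subset $B$ of the torus, let $B^\circ$ be the complement in $B$ of those hypersurfaces $u_c=1$ which do not contain $B$.

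Choose a chain $B_0\supset B_1\supset\dots\supset B_b=\{1\}$ in which $B_{j+1}$ is an irreducible component of a proper intersection $B_j\cap\{u_c=1\}$. Remove from $B_j$ the hypersurfaces $u_c=1$ not containing $B_{j+1}$. In the resulting affine variety, $B_{j+1}^\circ$ is a prime divisor, and $B_j^\circ$ is an open subset disjoint from it. Since $B_b^\delta=\Gm$, Lemma~\ref{lem:residue} shows by descending induction that $(B_0^\circ)^\delta$ is persistent.

Let $\nu$ be the valuation which Proposition~\ref{prop:helly} provides for $Y_0^\delta\to(B_0^\circ)^\delta$. It is non-negative on $s$, $t$ and all $\tau_c$, but not on $k[Y_0^\delta]$. Hence $\nu(\tr g)<0$ for an element $g$ of some rigid vertex group $W_v$. Restrict $\nu$ to $k(Y_0)$ and extend it to a real valuation of $k(Z_0)$. Then $\oW$ acts on the associated $\R$-tree of $\SL_2$ (cf. \cite{MS}). The element $g$ is hyperbolic, while the edge groups of $W_v$ fix points.

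If $x,y\in W_v$ fix an arc, they are simultaneously triangular modulo the maximal ideal of $\nu$. Thus $\nu(\tr[x,y]-2)>0$. This function lies in $k[Y_0]$, so it is zero by the choice of $\nu$. By Lemma~\ref{lem:generic}(a), $x$ and $y$ commute in $\oW$. This contradicts Step~3. Hence $\kappa+\sigma\geq r_W>|G:W|$.
\end{proof}

The next statement is the counterpart of the Euler characteristic bound in \cite[Prop.~3.2]{WZ}.

\begin{prop}\label{prop:bound}
Let $G$ be as in Theorem~\ref{thm:main}, and suppose that it is generated by $d$ elements. Then $G$ splits over a subgroup of order at most $5d$.
\end{prop}

\begin{proof}
We may assume that $G$ does not split over the trivial group. As $U$ is torsion free, $G$ is accessible (cf. \cite{Li}). So it acts minimally on a tree with finite edge stabilizers and with vertex stabilizers having at most one end. Any such tree induces a Grushko decomposition of $W$. Hence $\kappa+\sigma-1$ is at most the number of $W$-orbits of edges, and Theorem~\ref{thm:main} yields
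\begin{equation}\label{eq:mass}
\sum_e\frac1{|G_e|}\geq1,
\end{equation}
where $e$ runs through the $G$-orbits of edges.

Each edge stabilizer lies in a unique conjugate of $A$ (cf. \S\ref{ss:free}). Call two edges equivalent if these conjugates agree. The stabilizers of equivalent edges generate a finite group, which fixes a vertex. So the equivalence classes are subtrees. They have finite stabilizers, which intersect pairwise trivially.

We replace the tree by its tree of cylinders for this relation (cf. \cite{GL2}). It is again a tree of the kind considered, and segments of length $3$ now have trivial stabilizer. By R.~Weidmann's bound for acylindrical actions of freely indecomposable groups (cf. \cite[Thm.~1]{We}), there are at most $4d-3$ orbits of vertices. The quotient graph has first Betti number at most $d$, and thus at most $5d$ edges. The claim follows from \eqref{eq:mass}.
\end{proof}

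\subsection{The general case}

\begin{proof}[Proof of Theorem A]
By Theorem~\ref{thm:stall}, we may replace $G$ by a subgroup of finite index. Thus let $\hG=A\amalg B$, and choose non-trivial finite quotients $A_0$ and $B_0$ of the factors. The kernel of $\hG\to A_0\times B_0$ has $\widehat\Z$ as a free factor. So we may assume that $\hG=A\amalg F$ with $F$ free of rank $r\geq1$. If $A=1$ and $r=1$, then $G\simeq\Z$. Otherwise \eqref{eq:kurosh} allows us to assume that $r\geq2$.

Let $U$ be a characteristic subgroup of finite index in $G$. Consider the closed normal subgroups $N$ of $\hG$ which are contained in $\widehat U$, are topologically generated by the conjugates of $N\cap A$, and contain $N\cap G$ as a dense subgroup. Together they generate a largest such subgroup $\tU$. The group $G_U=G/(G\cap\tU)$ is residually finite, and
$$\widehat{G_U}=\hG/\tU=\big(A/(A\cap\tU)\big)\amalg F.$$
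If a non-trivial element of the image of $U$ in $G_U$ were conjugate into the first factor, adjoining its closed normal closure would enlarge $\tU$. So Proposition~\ref{prop:bound} applies. If $G$ is generated by $d$ elements, then $G_U$ acts non-trivially on a tree with edge stabilizers of order at most $5d$.

Precompose $G\to G_U$ with an automorphism of $G$ for which the length of the action is minimal. The kernel is still contained in $U$. Let $U$ run through a descending sequence with trivial intersection. As $G$ is not virtually abelian, Theorem~\ref{thm:short} shows that $G$ is not one-ended. Being infinite, $G$ splits over a finite group by Theorem~\ref{thm:stall}.
\end{proof}

\begin{proof}[Proof of Corollary B]
Profinite completion preserves free products, and the factors of $G$ are residually finite. Conversely, if $\hG$ is a non-trivial free profinite product, then $G$ is not cyclic, and by Theorem~A it splits over the trivial group.
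\end{proof}

\begin{proof}[Proof of Theorem C]
A finitely generated residually finite group $G$ has no ends exactly when $\hG$ is finite, and two ends exactly when $\hG$ is virtually $\widehat\Z$. Exclude these cases. If $G$ has infinitely many ends, it splits over a finite group $K$. A normal subgroup of finite index meeting $K$ trivially is then a non-trivial free product, so $\hG$ is virtually a non-trivial free profinite product. By Theorem~A, the converse holds as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} P.~Bardsley and R.W.~Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. \textbf{51} (1985), 295--317.

\bibitem{Ba} G.~Baumslag, \emph{Groups with the same lower central sequence as a relatively free group. I}, Trans. Amer. Math. Soc. \textbf{129} (1967), 308--321.

\bibitem{BPZ} V.R.~de Bessa, A.L.P.~Porto and P.A.~Zalesskii, \emph{Profinite genus of HNN-extensions with finite associated subgroups}, arXiv:2601.06934.

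\bibitem{Bh} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012), 1757--1786.

\bibitem{BK} R.M.~Bryant and L.G.~Kov\'acs, \emph{Tensor products of representations of finite groups}, Bull. London Math. Soc. \textbf{4} (1972), 133--135.

\bibitem{CB} O.~Cotton-Barratt, \emph{Detecting ends of residually finite groups in profinite completions}, Math. Proc. Cambridge Philos. Soc. \textbf{155} (2013), 379--389.

\bibitem{CS} M.~Culler and P.B.~Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. \textbf{117} (1983), 109--146.

\bibitem{De} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math., vol. 569, Springer, 1977.

\bibitem{GH} D.~Groves and M.~Hull, \emph{Homomorphisms to acylindrically hyperbolic groups I}, Trans. Amer. Math. Soc. \textbf{372} (2019), 7141--7190.

\bibitem{Gu} V.~Guirardel, \emph{Actions of finitely generated groups on $\R$-trees}, Ann. Inst. Fourier \textbf{58} (2008), 159--211.

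\bibitem{GL2} V.~Guirardel and G.~Levitt, \emph{Trees of cylinders and canonical splittings}, Geom. Topol. \textbf{15} (2011), 977--1012.

\bibitem{GL} \bysame, \emph{JSJ decompositions of groups}, Ast\'erisque \textbf{395} (2017).

\bibitem{Ha} M.~Hashimoto, \emph{Good filtrations of symmetric algebras and strong $F$-regularity of invariant subrings}, Math. Z. \textbf{236} (2001), 605--623.

\bibitem{HeR} W.~Herfort and L.~Ribes, \emph{Torsion elements and centralizers in free products of profinite groups}, J. Reine Angew. Math. \textbf{358} (1985), 155--161.

\bibitem{HoR} M.~Hochster and J.L.~Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen--Macaulay}, Adv. Math. \textbf{13} (1974), 115--175.

\bibitem{JZ} A.~Jaikin-Zapirain, \emph{The finite and soluble genus of finitely generated free and surface groups}, Res. Math. Sci. \textbf{10} (2023).

\bibitem{JSZ} A.~Jaikin-Zapirain, H.~Souza and P.A.~Zalesskii, \emph{Profinite detection of free products and free factors}, arXiv:2603.16674.

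\bibitem{JS} E.~Jaligot and Z.~Sela, \emph{Makanin--Razborov diagrams over free products}, Illinois J. Math. \textbf{54} (2010), 19--68.

\bibitem{Ke} S.P.~Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. \textbf{117} (1983), 235--265.

\bibitem{LS} M.W.~Liebeck and A.~Shalev, \emph{Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra \textbf{276} (2004), 552--601.

\bibitem{Li} P.A.~Linnell, \emph{On accessibility of groups}, J. Pure Appl. Algebra \textbf{30} (1983), 39--46.

\bibitem{MS} J.W.~Morgan and P.B.~Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures. I}, Ann. of Math. \textbf{120} (1984), 401--476.

\bibitem{Pa} S.~Payne, \emph{Boundary complexes and weight filtrations}, Michigan Math. J. \textbf{62} (2013), 293--322.

\bibitem{RZ} L.~Ribes and P.A.~Zalesskii, \emph{Profinite groups}, Springer, 2000.

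\bibitem{RS} E.~Rips and Z.~Sela, \emph{Structure and rigidity in hyperbolic groups. I}, Geom. Funct. Anal. \textbf{4} (1994), 337--371.

\bibitem{Sa} D.J.~Saltman, \emph{Lectures on division algebras}, Amer. Math. Soc., 1999.

\bibitem{St} J.R.~Stallings, \emph{Group theory and three-dimensional manifolds}, Yale University Press, 1971.

\bibitem{We} R.~Weidmann, \emph{The Nielsen method for groups acting on trees}, Proc. London Math. Soc. \textbf{85} (2002), 93--118.

\bibitem{WR} R.~Weidmann and C.~Reinfeldt, \emph{Makanin--Razborov diagrams for hyperbolic groups}, Ann. Math. Blaise Pascal \textbf{26} (2019), 119--208.

\bibitem{WZ} Th.~Weigel and P.A.~Zalesskii, \emph{Virtually free pro-$p$ products}, arXiv:1305.4887.

\bibitem{WiZ} H.~Wilton and P.A.~Zalesskii, \emph{Profinite detection of $3$-manifold decompositions}, Compos. Math. \textbf{155} (2019), 246--259.

\end{thebibliography}
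\end{document}
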